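\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title[Loop algebras and Suslin's conjecture]{Loop algebras and Suslin's conjecture for function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

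\begin{abstract}
We prove that $SK_1(A)$ is trivial for every central simple algebra $A$ of index prime to $p$ over the function field of a $p$-adic curve, as predicted by a conjecture of Suslin. The same holds over any complete discretely valued base field whose residue field has cohomological dimension at most one. The proof combines loop algebras with a base change theorem for the $K$-theory of orders on relative curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a central simple algebra over a field $F$. The kernel $SK_1(A)$ of the reduced norm $K_1(A)\to F^\times$ measures how far the elements of reduced norm one are from being products of commutators. It is trivial over $p$-adic fields \cite{NM}, over number fields and in squarefree index \cite{Wa}, and over perfect fields of cohomological dimension at most two \cite{Su2,Y}. Platonov \cite{Pl} found nontrivial examples over $\Q_p((x))((y))$, a field of cohomological dimension four. Suslin \cite{Su3} conjectured that $SK_1(A)$ is always trivial in cohomological dimension three.

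The conjecture is known in degree four, by work of Rost and Merkurjev \cite{Me}, and over certain henselian fields \cite{So}. Function fields of $p$-adic curves are a basic test case. There the best result known to us is due to Bhaskhar \cite{Bh}, who proved that $SK_1(A)=0$ when $A$ has prime exponent $\ell\ne p$ and $F$ contains a primitive root of unity of order $\ell^2$. The unitary analogue is studied in \cite{Pe}. For the image of the reduced norm over these fields see \cite{PPS}, and for the Kneser--Tits problem in cohomological dimension two see \cite{Ce}.

We remove the restrictions on the exponent and on the roots of unity. \emph{If $F$ is the function field of a $p$-adic curve, then $SK_1(A)=0$ for every $A$ of index prime to $p$.} More generally, let $F$ be the function field of a curve over a complete discretely valued field with residue field $k$. We show in Theorem \ref{main} that $SK_1(A)$ has no $\ell$-torsion whenever $\ell\neq\operatorname{char}k$ and $k$ has $\ell$-cohomological dimension at most one. In residue characteristic zero this covers all algebras. Our method does not reach the $p$-primary part in residue characteristic $p$, nor arbitrary fields of dimension three.

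The plan of the proof has a parallel in the classification of three-point Lie algebras by Chernousov, Gille and Pianzola \cite{CGP}. They regard their algebras as twisted forms over a curve. Since the base has dimension one, the connected part of the structure group contributes nothing. What remains is the monodromy around the punctures, whose model is the loop algebra of a Kummer covering. We regard $A$ as a twisted form of a matrix algebra over a relative curve. The role of their vanishing theorem is played by the absence of obstructions to deforming modules on a curve. In Section 4 we deduce that the $K$-theory of an order, with finite coefficients, is that of its closed fibre. In Section 5 we describe $A$ near each closed point by its monodromy, as a loop algebra in two variables. These two steps reduce the problem to the residue fields, which are dealt with in Section 3. The pieces are assembled in Section 6.

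Several ideas are borrowed. The comparison of the $K$-theory of an algebra with its \'etale version, as a tool for $SK_1$, appears in the work of Kahn and Levine \cite{KL}. Section 4 adapts the rigidity arguments of Suslin \cite{Su1}, Gabber \cite{Ga} and Suslin--Voevodsky \cite{SV}, together with the method of left Kan extensions of \cite[Appendix A]{EHKSY}. Loop torsors over two-dimensional local rings were used by Gille and Parimala \cite{GP} for twisted flag varieties.

\section{Notation and conventions}

We fix a prime $\ell$, invertible in all fields and on all schemes considered. The symbol $\cd$ stands for $\ell$-cohomological dimension, and $M\{\ell\}$ for the $\ell$-primary torsion of an abelian group $M$. The letter $m$ denotes a power of $\ell$ or $\infty$, with the convention $\Z/\infty=\Q_\ell/\Z_\ell$.

An \emph{algebra} over a scheme $Y$ is a sheaf $\cA$ of associative unital $\cO_Y$-algebras which is locally free of finite rank. Its pullbacks are denoted by the same letter. We write $K(Y,\cA)$ for the nonconnective $K$-theory spectrum of perfect complexes of $\cA$-modules, and omit $Y$ when it is affine. If $Y$ has an ample line bundle, the connective cover $K_{\ge0}(Y,\cA)$ is the $K$-theory of the exact category of locally projective $\cA$-modules of finite type.

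For a spectrum $X$, let $X/\infty$ be the colimit of the spectra $X/\ell^\nu$. Let $LX$ be the $K(1)$-localization of $X$ at $\ell$, and put
$$\Psi X=\operatorname{fibre}\big(X/\infty\to (LX)/\infty\big).$$
The functor $\Psi$ is exact, commutes with filtered colimits, and inverts mod $\ell$ equivalences. As $L$ kills spectra that are bounded above, the groups $\pi_i\Psi X$ with $i\ge1$ depend only on the connective cover of $X$.

We abbreviate $\Psi K(Y,\cA)$ to $\Psi(Y,\cA)$ and denote its homotopy groups by $\Psi_i(Y,\cA)$. For a ring $A$, the homotopy groups of $K(A)/m$ and $LK(A)/m$ are denoted by $K_i(A;m)$ and $L_i(A;m)$. There are exact sequences
\begin{gather*}
\cdots\to\Psi_i(A)\to K_i(A;\infty)\xrightarrow{\lambda_i}L_i(A;\infty)\to\Psi_{i-1}(A)\to\cdots,\\
0\to K_i(A)\otimes\Z/\infty\to K_i(A;\infty)\xrightarrow{\partial}K_{i-1}(A)\{\ell\}\to0.
\end{gather*}

Let $Y$ be noetherian, separated and of finite dimension. For $y\in Y$, let $\Psi^y(\cA)$ be the fibre of
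$$\Psi(\Spec\cO_{Y,y},\cA)\to\Psi(\Spec\cO_{Y,y}\setminus\{y\},\cA).$$
We use the following standard properties of $K$-theory.

\smallskip
\noindent (K1) \emph{Localization and excision} \cite{TT}. The spectrum $\Psi^y(\cA)$ is unchanged when $\cO_{Y,y}$ is replaced by its henselization. Codimension of support gives a finite filtration of $\Psi(Y,\cA)$ whose graded pieces are sums of the $\Psi^y(\cA)$. In particular:
\begin{itemize}
\item[(a)] If $\Psi_i^y(\cA)=0$ for all $y$, then $\Psi_i(Y,\cA)=0$.
\item[(b)] Let $Y$ be integral with generic point $\eta$. If $\Psi_i(Y,\cA)=0$ and $\Psi^y_{i-1}(\cA)=0$ for all $y\ne\eta$, then $\Psi_i(\cA_\eta)=0$.
\end{itemize}

\noindent (K2) \emph{Resolution and d\'evissage} \cite{Q}. If $\cA_y$ has finite global dimension, then $\Psi^y(\cA)\simeq\Psi(\cA_y/\rad\cA_y)$.

\smallskip
\noindent (K3) \emph{Homotopy invariance} \cite{We1,We2}. The map $K(Y,\cA)\to K(\mathbb A^1_Y,\cA)$ has a retraction, and the homotopy groups of its cofibre are $\Z[1/\ell]$-modules. The mod $\ell$ $K$-theory of a ring is unchanged on dividing by a nilpotent ideal.

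\smallskip
The $\ell$-local $K$-theory of a central simple algebra depends only on the $\ell$-primary component of its Brauer class. Thus, for a finite dimensional algebra $\Lambda$ over a field $E$, the spectrum $\Psi(\Lambda)$ is a finite sum of spectra $\Psi(D)$. Here each $D$ is a central division algebra of $\ell$-power degree over a finite extension of $E$.

\section{Application of the norm residue theorem}

Let $E$ be a field with $\cd E<\infty$ and separable closure $E_s$. Let $A$ be a central division $E$-algebra whose degree $d$ is a power of $\ell$. We need three known results.

\smallskip
\noindent (F1) If $\cd E\le n$, then $\Psi_i(E)=0$ for $i\ge\max(n-2,0)$. This is the Lichtenbaum--Quillen conjecture for fields, a consequence of the norm residue theorem of Rost and Voevodsky. See \cite{RO,CM}.

\smallskip
\noindent (F2) The functor $E'\mapsto LK(A\otimes_EE')/m$ satisfies \'etale hyperdescent over $E$ \cite{Th,CM}. By Morita equivalence and Suslin's computation of $K(E_s)/m$, its homotopy sheaves are $\Z/m(j)$ in degree $2j$ and zero in odd degrees. Hence there is a convergent spectral sequence
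$$H^s(E,\Z/m(j))\Longrightarrow L_{2j-s}(A;m).$$

\noindent (F3) If $\cd E\le2$, then $\Nrd:K_1(A)\to E^\times$ is bijective. Indeed, the kernel and cokernel are killed by $d$, so by transfer we may assume that $E$ is perfect with pro-$\ell$ absolute Galois group. Surjectivity is then \cite[Theorem 24.8]{Su2}. Injectivity follows from \cite{Y}, where it is proved whenever all reduced norms over all finite extensions of $E$ are surjective.

\smallskip
If $\cd E\le3$, then (F2) gives an exact sequence
\begin{equation}\label{L2}
0\to H^2(E,\Z/m(2))\to L_2(A;m)\to H^0(E,\Z/m(1)).
\end{equation}
If $\cd E\le 2$, it also gives
\begin{equation}\label{Lodd}
L_{2j-1}(A;m)=H^1(E,\Z/m(j)).
\end{equation}
The last map in \eqref{L2} is restriction to $E_s$. Since $K_2(E_s)$ is $\ell$-divisible, the image of $K_2(A)$ in $L_2(A;m)$, for finite $m$, lies in $H^2(E,\Z/m(2))$.

A maximal subfield $E'$ of $A$ is separable of degree $d$ and splits $A$. Restriction of scalars gives maps
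$$a:K(E')\simeq K(A\otimes_EE')\to K(A),\qquad b:K(E')\to K(E).$$
Both extend to maps of \'etale sheaves over $E$ which are the sum map on stalks. So both induce the corestriction on the groups in \eqref{L2} and \eqref{Lodd}.

\begin{lemma}\label{criterion}
Assume that $\cd E\le3$.

{\rm (i)} The composite of $\lambda_2$ with $L_2(A;\infty)\to H^0(E,\Z/\infty(1))=E^\times\{\ell\}$ is $\Nrd\circ\,\partial$. Moreover $\lambda_2$ maps $K_2(A)\otimes\Z/\infty$ onto $H^2(E,\Z/\infty(2))$.

{\rm (ii)} If $\Psi_2(A)=0$, then $SK_1(A)=0$.
\end{lemma}

\begin{proof}
(i) The first assertion holds because $\partial$ identifies $K_2(E_s;\infty)$ with $E_s^\times\{\ell\}$. It shows that $K_2(A)\otimes\Z/\infty$ maps into $H^2(E,\Z/\infty(2))$.

For $A=E$ the map $\lambda_2$ is bijective by (F1), so that $K_2(E)\otimes\Z/\infty\simeq H^2(E,\Z/\infty(2))$. In particular this group is divisible, and the corestriction from a maximal subfield $E'$ of $A$ is onto. The same isomorphism holds for $E'$, and we conclude by applying $a$.

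(ii) The group $SK_1(A)$ is killed by $d$, so any $x\in SK_1(A)$ has the form $\partial y$. By (i) we have $\lambda_2(y)=\lambda_2(y')$ for some $y'\in K_2(A)\otimes\Z/\infty$. The hypothesis makes $\lambda_2$ injective. Hence $x=\partial y'=0$.
\end{proof}

\begin{proposition}\label{fields}
Let $\Lambda$ be a finite dimensional $E$-algebra.

{\rm (i)} If $\cd E\le1$, then $\Psi_i(\Lambda)=0$ for all $i\ge0$.

{\rm (ii)} If $\cd E\le2$, then $\Psi_1(\Lambda)=\Psi_2(\Lambda)=0$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda=A$ is as above. In case (i) we have $A=E$, and (F1) applies. In case (ii) we must show that $\lambda_1$ is injective, $\lambda_2$ is bijective and $\lambda_3$ is surjective.

For $i=1,2$ put $T_i=\bigoplus_{E'}K_i(E')$, where $E'$ runs over the maximal subfields of $A$. Consider $a:T_i\to K_i(A)$ and $b:T_i\to K_i(E)$. The image of $a$ contains $dK_i(A)$, so $a\otimes\Z/\infty$ is onto. The map $b$ is onto: for $i=1$ by (F3), and for $i=2$ by the projection formula applied to symbols.

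Let $\varphi:K_i(A)\to K_i(E)$ be restriction of scalars. Then $\varphi a=d\,b$. The kernel of $\varphi$ is killed by $d^2$, because $A\otimes_EA\simeq A^{d^2}$ as bimodules. Therefore
\begin{equation}\label{tors}
b(\tau)\in K_i(E)\{\ell\}\ \Longrightarrow\ a(\tau)\in K_i(A)\{\ell\}.
\end{equation}

Let $\tau\in T_i\otimes\Z/\infty$. The elements $\lambda_i(a\tau)$ and $\lambda_i(b\tau)$ of $H^i(E,\Z/\infty(i))$ are the same sum of corestrictions. If it vanishes, then $b\tau=0$ by (F1). As $b$ is onto, $\tau$ then comes from $\ker(b)\otimes\Z/\infty$, and $a\tau=0$ by \eqref{tors}. Thus $\lambda_i$ is injective on $K_i(A)\otimes\Z/\infty$. Since $K_0(A)=\Z$, the map $\lambda_1$ is injective. By Lemma \ref{criterion}(i) and (F3), the map $\lambda_2$ is bijective.

It remains to treat $\lambda_3$, whose target is $H=H^1(E,\Z/\infty(2))$. By (F1) for a maximal subfield, its image contains the corestrictions from that subfield, hence contains $dH$. Let
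$$\beta:H\to H^2(E,\Z/d(2))$$
be the connecting homomorphism for multiplication by $d$. Its kernel is $dH$. The homotopy sheaves of the cofibre sequence $LK/d\to LK/\infty\to LK/\infty$ form short exact sequences. So, for $A$ as well as for $E$, the Bockstein $L_3(-;\infty)\to L_2(-;d)$ is identified with $\beta$ by \eqref{L2} and \eqref{Lodd}.

Let $u\in H$. By (F1) we have $u=\lambda_3(v)$ with $v\in K_3(E;\infty)$. Write $\partial v=b(\tau)$ with $\tau\in T_2$. By \eqref{tors} there is $y\in K_3(A;\infty)$ with $\partial y=a(\tau)$. Up to a common sign, $\beta\lambda_3(y)$ and $\beta(u)$ are the images of $a(\tau)$ and $b(\tau)$ in $H^2(E,\Z/d(2))$. These are again the same sum of corestrictions. Hence $u-\lambda_3(y)\in dH$, and $u$ lies in the image of $\lambda_3$.
\end{proof}

\section{Base change for algebras over relative curves}

\begin{theorem}\label{basechange}
Let $B$ be a noetherian henselian local ring with residue field $k$. Let $Y$ be a flat projective $B$-scheme with fibres of dimension at most one, and let $\cA$ be an algebra over $Y$. Then
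$$K_{\ge0}(Y,\cA)/\ell\to K_{\ge0}(Y_k,\cA)/\ell$$
is an equivalence. In particular $\Psi_i(Y,\cA)\simeq\Psi_i(Y_k,\cA)$ for $i\ge1$.
\end{theorem}

For a $B$-algebra $S$, or an affine $B$-scheme, put $\cF(S)=K_{\ge0}(Y_S,\cA)/\ell$. This functor commutes with filtered colimits of algebras, and it is homotopy invariant by (K3). Its homotopy groups are killed by $N=\ell^2$. Restriction of scalars gives it transfers for finite locally free morphisms, compatible with base change. We need three lemmas before proving the theorem.

\begin{lemma}\label{compact}
Let $V$ be a smooth affine curve over $B$ with a section $\sigma$. Then $\sigma$ has an affine open neighbourhood of the form $C\setminus Z$, where $C$ is projective over $B$ and $Z\subset C$ is a closed subscheme finite over $B$.
\end{lemma}

\begin{proof}
Embed $V$ as an open subscheme of a projective $B$-scheme $C_0$. The image $D$ of $\sigma$ is an effective Cartier divisor on $C_0$. The maps
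$$H^1(C_0,\cO((n-1)D))\to H^1(C_0,\cO(nD))$$
are surjections of finite $B$-modules, so they are bijective for large $n$. For such $n$, some section of $\cO(nD)$ generates it along $D$. Together with the canonical section it defines a morphism $\pi:C_0\to\mathbb P^1_B$ with $\pi^{-1}(\infty)=nD$.

Consider the union of $C_0\setminus V$ and the locus where $\pi$ is not quasi-finite. Its image is closed and misses $\infty$, so it lies in the zero scheme $Z_0$ of a monic polynomial of positive degree. The open set $U=\mathbb P^1_B\setminus Z_0$ is affine, and $\pi^{-1}(U)$ is a neighbourhood of $\sigma$ in $V$ which is finite over $U$. Take $C=\Spec_{\mathbb P^1_B}\pi_*\cO_{C_0}$, and let $Z$ be the inverse image of $Z_0$.
\end{proof}

\begin{lemma}\label{rigid}
Let $S$ be a smooth $B$-algebra with a $B$-homomorphism $S\to k$, and let $S^h$ be its henselization at the kernel. Then $\cF(B)\to\cF(S^h)$ is an equivalence.
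\end{lemma}

\begin{proof}
The ring $S^h$ is the henselization of a polynomial ring over $B$ at the origin of the closed fibre. By induction we may assume that there is one variable. Write $B'=S^h$. The map $B\to B'$ has a retraction, so only surjectivity on homotopy groups is at issue.

A class in $\pi_*\cF(B')$ comes from an affine \'etale neighbourhood $V$ of the origin, which has a section through that point. By Lemma \ref{compact} we may take $V=C\setminus Z$. Extend scalars to $B'$, keeping the same letters. Now $V$ has two sections which agree over $k$: the section $\sigma_0$ coming from $B$, and the tautological section $\sigma_1$. It suffices to show that $\sigma_0^*=\sigma_1^*$ as maps $\pi_*\cF(V)\to\pi_*\cF(B')$.

Let $\Pic(C,Z)$ be the group of line bundles $M$ on $C$ equipped with a trivialization over $Z$. Call a section of $M$ \emph{normalized} if it restricts to this trivialization. The zero scheme $D$ of a normalized section is closed in $C$ and lies in the affine scheme $V$, so it is finite over $B'$. It is flat because $V$ is a smooth curve. Restriction to $D$ followed by transfer gives an operator
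$$e(M):\pi_*\cF(V)\to\pi_*\cF(B').$$

This operator does not depend on the section. Indeed, if $s$ and $s'$ are normalized, the zero scheme of $(1-T)s+Ts'$ is finite and flat over $B'[T]$, and $\cF$ is homotopy invariant. We also have $e(M_1\otimes M_2)=e(M_1)+e(M_2)$ when both $M_i$ have normalized sections. This follows from the additivity theorem and the exact sequence
$$0\to\cO_{D_1}(-D_2)\to\cO_{D_1+D_2}\to\cO_{D_2}\to0,$$
since line bundles on the semilocal scheme $D_1$ are trivial. Finally $e(\cO(\sigma_i))=\sigma_i^*$.

Let $j:V\to C$ be the inclusion. The Kummer sequence embeds $\Pic(C,Z)/N$ in $H^2_{\text{\'et}}(C,j_!\mu_N)$. By proper base change this group equals $H^2_{\text{\'et}}(C_k,j_!\mu_N)$. As the two sections agree over $k$, we get $\cO(\sigma_0-\sigma_1)\simeq M^{\otimes N}$ in $\Pic(C,Z)$ for some $M$.

Let $P$ be a high power of an ample line bundle, trivialized over the semilocal scheme $Z$. Then $P$ and $M\otimes P$ have normalized sections, and
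$$\sigma_0^*+N\,e(P)=\sigma_1^*+N\,e(M\otimes P).$$
Since $N$ kills $\pi_*\cF(B')$, the lemma follows.
\end{proof}

The next lemma is the only place where the dimension of the fibres enters.

\begin{lemma}\label{stack}
The groupoids of locally projective $\cA$-modules of finite type on $Y_S$ form a smooth algebraic stack over $B$ with affine diagonal.
\end{lemma}

\begin{proof}
Vector bundles on $Y$ form an algebraic stack, locally of finite presentation and with affine diagonal \cite{Lie}. The $\cA$-module structures on a vector bundle are parametrized by an affine scheme of finite presentation over the base.

Such a module is projective near a point $y$ if and only if its fibre is projective over $\cA\otimes k(y)$. To see this, lift idempotents to the henselization and apply Nakayama's lemma. Since $Y$ is proper, local projectivity is therefore an open condition on the base.

Let $S'\to S$ be a surjection with kernel $J$ of square zero, and let $M$ be a locally projective module on $Y_S$. Locally $M$ lifts to $Y_{S'}$, uniquely up to isomorphism. The obstruction to a global lift lies in
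$$H^2\big(Y_S,\mathcal End_{\cA}(M)\otimes_SJ\big).$$
This group vanishes because $S$ is affine and the fibres have dimension at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{basechange}]
Let $I$ be the category of smooth $B$-algebras $S$ equipped with a $B$-homomorphism to $k$. It has finite coproducts, so it is sifted and weakly contractible. By \cite[Proposition A.0.4]{EHKSY}, a smooth algebraic stack $\mathcal M$ over $B$ with quasi-affine diagonal is left Kan extended from smooth $B$-algebras. In particular $\mathcal M(k)$ is the homotopy colimit over $I$ of the groupoids $\mathcal M(S)$.

The $r$-th term of Waldhausen's $S_\bullet$-construction is the groupoid of chains $M_1\subset\dots\subset M_r$ of $\cA$-modules with locally projective successive quotients, the first being $M_1$. These are exactly the locally projective modules over the algebra of upper triangular $r\times r$ matrices with entries in $\cA$. So Lemma \ref{stack} applies to each term. The realization of the $S_\bullet$-construction is the underlying space of $\Sigma K_{\ge0}$. The underlying space functor on connective spectra preserves sifted colimits and detects equivalences. It follows that $\operatorname{colim}_I\cF(S)\simeq\cF(k)$.

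Now consider the maps
$$\cF(B)\xrightarrow{f}\operatorname{colim}_I\cF(S)\xrightarrow{g}\operatorname{colim}_I\cF(S^h)\xrightarrow{h}\cF(k).$$
We have just seen that $hg$ is an equivalence. So is $gf$, by Lemma \ref{rigid} and the contractibility of $I$. Hence $g$, $f$ and $h$ are equivalences.
\end{proof}

\begin{corollary}\label{local}
Let $\cO$ be a noetherian henselian local ring whose residue field has $\cd\le1$.

{\rm (i)} For every algebra $\Lambda$ over $\cO$ we have $\Psi_i(\Lambda)=0$ for $i\ge1$.

{\rm (ii)} Suppose that $\cO$ is an excellent domain of dimension one, with fraction field $E$. For every finite dimensional $E$-algebra $A$ we have $\Psi_i(A)=0$ for $i\ge1$.
\end{corollary}

\begin{proof}
(i) Apply Theorem \ref{basechange} with $Y=\Spec\cO$, and then Proposition \ref{fields}(i).

(ii) The normalization of $\cO$ in a finite extension of $E$ is a henselian discrete valuation ring, finite over $\cO$. So we may assume that $\cO$ is a discrete valuation ring and that $A$ is central simple. A maximal order $\Lambda$ of $A$ is hereditary \cite{Re}. The result follows from (K1)(b), using (i), (K2) and Proposition \ref{fields}(i).
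\end{proof}

\section{Loop algebras over two-dimensional local rings}

In this section $\cO$ is an excellent henselian regular local ring of dimension two, whose residue field has $\cd\le1$. Let $x$ be its closed point, $E$ its fraction field and $(s,t)$ a regular system of parameters. Let $A$ be a central simple $E$-algebra of $\ell$-power index whose class comes from $\Br(U)$, where $U=\Spec\cO[1/st]$.

By a \emph{Kummer covering} we mean a ring
$$\cO'=\cO_1[s^{1/n},t^{1/n}],$$
where $n$ is a power of $\ell$ and $\cO_1$ is a connected finite Galois \'etale extension of $\cO$ containing the $n$-th roots of unity. The ring $\cO'$ is regular, finite and free over $\cO$, and Galois over $U$. Let $\Gamma$ be the Galois group. A normalized $2$-cocycle $c$ of $\Gamma$ with values in $\mu_n$ defines a crossed product
$$\cB=\bigoplus_{\gamma\in\Gamma}\cO'u_\gamma,\qquad u_\gamma f=\gamma(f)u_\gamma,\qquad u_\gamma u_\delta=c(\gamma,\delta)u_{\gamma\delta}.$$

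\begin{remark}
The opposite of $\cB$ is the algebra of $\Gamma$-invariants in the matrix algebra $\operatorname{End}_{\cO'}(\cB)$. The action is the Galois action twisted by monomial matrices whose nonzero entries are roots of unity. Thus $\cB$ is a two-variable associative analogue of the loop algebras of \cite[\S4]{CGP}. We keep its integral structure along $st=0$, because this is what $K$-theory can compute with.
\end{remark}

\begin{lemma}\label{loop}
There is an algebra $\cB$ as above such that $\cB\otimes_\cO E$ is Brauer equivalent to $A$. Every such $\cB$ has global dimension at most two.
\end{lemma}

\begin{proof}
Since $\Br(U)$ injects into $\Br(E)$, the class of $A$ lifts to $H^2(U,\mu_q)$ for some power $q$ of $\ell$. Let $U_\infty$ be the limit of the restrictions to $U$ of all Kummer coverings, and let $\Pi$ be its Galois group.

By absolute purity \cite{Fu}, the cohomology of $\cO^{sh}[1/st]$ with coefficients in $\Z/q$ is the exterior algebra on the Kummer classes of $s$ and $t$. The same holds for each ring $\cO^{sh}[s^{1/n},t^{1/n}][1/st]$, with the classes of $s^{1/n}$ and $t^{1/n}$. In the limit we get $H^i(U_\infty,\mu_q)=0$ for $i>0$. The Hochschild--Serre spectral sequence gives $H^2(U,\mu_q)=H^2(\Pi,\mu_q)$. So our class is inflated from the group $\Gamma$ of a Kummer covering with $q\mid n$. This proves the first assertion.

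The trace $\cO'\to\cO$ is onto, because $\cO_1/\cO$ is \'etale and $n$ is invertible. Choose $\theta\in\cO'$ of trace one. For a left $\cB$-module $M$, the map
$$v\mapsto\sum_\gamma u_\gamma\otimes\theta u_\gamma^{-1}v$$
is a $\cB$-linear section of $\cB\otimes_{\cO'}M\to M$. Now $\cO'$ is regular of dimension two and $\cB$ is free over it. Hence $M$ has projective dimension at most two. The argument for right modules is symmetric.
\end{proof}

\begin{proposition}\label{points}
{\rm (i)} We have $\Psi_2(A)=0$.

{\rm (ii)} Let $\cA$ be an algebra over $\cO$ with generic fibre $A$, which is hereditary at every prime of height one. Then $\Psi_1^x(\cA)=0$.
\end{proposition}

\begin{proof}
(i) Take $\cB$ as in Lemma \ref{loop}. By Corollary \ref{local}(i) we have $\Psi_2(\cB)=0$. For every nongeneric point $y$, property (K2) gives $\Psi^y(\cB)\simeq\Psi(\cB_y/\rad\cB_y)$. Its first homotopy group vanishes: by Proposition \ref{fields}(i) if $y=x$, and by Corollary \ref{local}(ii) if $y$ has height one. Now apply (K1)(b) and Morita invariance.

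(ii) Let $W=\Spec\cO\setminus\{x\}$. We have $\Psi_2^y(\cA)=0$ for all $y\in W$. At the generic point this is (i), and at the other points it follows from (K2) and Corollary \ref{local}(ii). So $\Psi_2(W,\cA)=0$ by (K1)(a). In the exact sequence
$$\Psi_2(W,\cA)\to\Psi_1^x(\cA)\to\Psi_1(\cA)$$
the last group also vanishes, by Corollary \ref{local}(i).
\end{proof}

\section{Reduced Whitehead groups over $p$-adic curves}

\begin{theorem}\label{main}
Let $R$ be a complete discrete valuation ring with residue field $k$. Let $F$ be a finitely generated extension of transcendence degree one of the fraction field of $R$. Suppose that $\ell\ne\operatorname{char}k$ and that $k$ has $\ell$-cohomological dimension at most one. Then $SK_1(A)\{\ell\}=0$ for every central simple $F$-algebra $A$.
\end{theorem}

\begin{proof}
By primary decomposition we may assume that $A$ is a division algebra of $\ell$-power degree. We have $\cd F\le3$ by \cite[II.4]{Se}. According to Lemma \ref{criterion}(ii), it is enough to prove that $\Psi_2(A)=0$.

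By resolution of singularities for excellent surfaces \cite{Lip}, the field $F$ has a regular model $\cX$, flat and projective over $R$, such that $A$ extends to an Azumaya algebra outside a strict normal crossings divisor. Let $\cA$ be a maximal $\cO_\cX$-order in $A$. It is reflexive, hence locally free, and it is hereditary at the points of codimension one. We check the two hypotheses of (K1)(b) for $i=2$.

\smallskip
\emph{First, $\Psi_1^y(\cA)=0$ for every nongeneric point $y$ of $\cX$.} Suppose that $y$ has codimension one. Its residue field is a finite extension of the fraction field of $R$, or the function field of a curve over $k$. In both cases it has $\cd\le2$, and we apply (K2) and Proposition \ref{fields}(ii).

Suppose that $y$ is closed. The henselization of $\cO_{\cX,y}$ is a ring of the kind considered in Section 5, and the class of $A$ is unramified outside $st=0$ for suitable parameters $s,t$. Since henselization is ind-\'etale, $\cA$ remains hereditary at the primes of height one. So Proposition \ref{points}(ii) applies.

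\smallskip
\emph{Second, $\Psi_2(\cX,\cA)=0$.} By Theorem \ref{basechange} this group equals $\Psi_2(\cX_k,\cA)$. By (K1)(a) it suffices to show that $\Psi_2^y(\cA)=0$ for every $y\in\cX_k$, the supports now being taken in the scheme $\cX_k$.

If $y$ is a generic point of $\cX_k$, its local ring is artinian. Then (K3) gives $\Psi^y(\cA)\simeq\Psi(\cA\otimes k(y))$, and Proposition \ref{fields}(ii) applies.

If $y$ is closed, let $\cO$ be the henselization of $\cO_{\cX_k,y}$ and let $W$ be its punctured spectrum. The scheme $W$ is artinian. Its residue fields are the fraction fields of the one-dimensional domains $\cO/\mathfrak p$, for $\mathfrak p$ a minimal prime. By (K3) and Corollary \ref{local}, both ends of the exact sequence
$$\Psi_3(W,\cA)\to\Psi_2^y(\cA)\to\Psi_2(\Spec\cO,\cA)$$
are zero. This completes the proof.
\end{proof}

\begin{remark}
Unless $\ell=2$ and $k$ is formally real, one has $\cd F=\cd k+2$ \cite[II.4]{Se}. Apart from that case, the hypothesis on $k$ is therefore the $\ell$-part of the hypothesis of Suslin's conjecture for $F$.
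\end{remark}

\begin{remark}
The invertibility of $\ell$ in $k$ is essential both for Theorem \ref{basechange} and for the Kummer coverings of Section 5. For an algebra of index divisible by $p^2$ over the function field of a $p$-adic curve, the vanishing of $SK_1(A)\{p\}$ is not settled here.
\end{remark}

Recall that $SK_1(A)$ is killed by the index of $A$, and that its $p$-primary part vanishes when $p^2$ does not divide the index \cite{Wa}. Recall also that for $r\ge2$ it is the quotient of ${\rm SL}_r(A)$ by the subgroup generated by the elementary matrices. Since finite fields have cohomological dimension one, Theorem \ref{main} yields the following.

\begin{corollary}
Let $A$ be a central simple algebra over a field $F$. Assume one of the following.
\begin{itemize}
\item[(i)] $F$ is the function field of a curve over a nonarchimedean local field of residue characteristic $p$, and $p^2$ does not divide the index of $A$.
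\item[(ii)] $F$ is the function field of a curve over $k((t))$, where $k$ has characteristic zero and cohomological dimension at most one, for example $k=\mathbb C(x)$ or $k=\mathbb C((x))$.
\end{itemize}
Then $SK_1(A)=0$. In particular, for $r\ge2$ the group ${\rm SL}_r(A)$ is generated by elementary matrices, so the Kneser--Tits problem has a positive answer for it. \qed
\end{corollary}

\end{document}
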